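\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathcal A}
\newcommand{\Hh}{\mathcal H}
\newcommand{\Ll}{\mathcal L}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}
\title[Orthogonal polynomials for log-concave weights]
{Asymptotic behavior of orthogonal polynomials. Arbitrary log-concave weights}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the orthonormal polynomials $P_n$ of every log-concave weight on the line obey the Liouville--Green formula. No smoothness, symmetry or growth condition is imposed, and all constants are absolute. The remainder at a point $x$ is $O(1/\log M)$, where $M$ is the semiclassical number of zeros of $P_n$ on the sparser side of $x$. This rate cannot be improved. It follows that Freud's asymptotics of the recurrence coefficients and Nevai's bound on $P_n$ hold uniformly in the whole log-concave class. The same results are obtained for a class of weights on the half-line that belong to the critical case. This class contains both regular weights and singular ones, for which the moment problem is indeterminate.
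\end{abstract}

\maketitle

\section{Introduction}

\subsection{Orthogonal polynomials and Jacobi operators}

Let $w\ge0$ be a weight on $\R$ with finite moments. Its orthonormal polynomials $P_n$, taken with positive leading coefficients, satisfy
\begin{equation}\label{RR}
a_{n-1}P_{n-1}(z)+b_nP_n(z)+a_nP_{n+1}(z)=zP_n(z),\qquad a_n>0,\quad b_n\in\R,
\end{equation}
with $P_{-1}=0$. The left-hand side defines a symmetric Jacobi operator $J_0$ on the finitely supported sequences in $\ell^2(\mathbb Z_+)$. It is essentially self-adjoint exactly when $\{P_n(i)\}\notin\ell^2$. Put
\[
\gamma_n=\frac{b_n}{2\sqrt{a_{n-1}a_n}} .
\]
The case $|\gamma_n|\to1$ is called critical. The Laguerre weight is its basic example.

\subsection{Earlier asymptotic results}

One way to study $P_n$ for large $n$ starts from the coefficients; for growing $a_n$, see \cite{JN,AG,NS,Y1,Y2}. In \cite{Y1}, D.~R.~Yafaev treats \eqref{RR} as an equation of Schr\"odinger type. He chooses an Ansatz of the Liouville--Green kind and corrects it by means of a Volterra equation. For $a_n\sim n^\sigma$ he distinguishes the non-critical, critical and doubly critical cases. Each of them changes from regular to singular, at $\sigma=1$, $3/2$ and $2$, respectively. Each also needs its own formula and an expansion of the coefficients. This raises the question of how general the Liouville--Green behavior is. Does one formula hold throughout a natural class which is defined without any expansion?

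The other way starts from the weight $w=e^{-Q}$. Three problems have shaped this part of the theory. The first is Freud's conjecture on the asymptotics of $a_n$. For $Q=|x|^\beta$ it was proved by D.~S.~Lubinsky, H.~N.~Mhaskar and E.~B.~Saff \cite{LMS}, and broad classes of even weights were treated by V.~Totik \cite{To}. The second is Nevai's conjecture on the size of $wP_n^2$, proved for Freud weights by A.~L.~Levin and D.~S.~Lubinsky \cite{LL92}. The third is the pointwise asymptotics of $P_n$ on the real line. It was found by E.~A.~Rakhmanov \cite{Ra} and by T.~Kriecherbauer and K.~McLaughlin \cite{KM} for Freud weights, by P.~Deift et al.\ \cite{DKMVZ} for polynomial $Q$, and by K.~McLaughlin and P.~Miller \cite{MM} for varying convex fields with two Lipschitz derivatives.

The most general treatment of all three problems known to us is the monograph \cite{LL01}; see \cite{LL05} for the half-line. There $Q$ is convex, $xQ'/Q$ is quasi-monotone and bounded below by a number larger than $1$, and $Q'$ satisfies a local Dini or H\"older condition. The constants depend on $Q$. These assumptions exclude corners of $Q$, linear growth and irregular growth. Bounds that are uniform in the weight are available for special families, such as the Jacobi weights \cite{Kr}.

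We show that convexity alone suffices for all three problems, and that the constants can be chosen independently of $Q$. As far as we know, none of the three conclusions was available for the whole log-concave class, even with constants depending on the weight.

\section{Main results}

\subsection{A universal asymptotic formula}

We consider two classes of weights.

\smallskip
\emph{Class I.} Here $w=e^{-Q}$, where $Q:\R\to(-\infty,+\infty]$ is convex and lower semicontinuous, and $0<\int w\,dx<\infty$. The support of $w$ may be an interval, a half-line or the line. We put $p=0$.

\smallskip
\emph{Class II.} Here $w=x^pe^{-Q}$ for $x>0$, where $|p|\le1/2$ and
\begin{equation}\label{II}
Q(x)=\int_0^x\frac{T(t)}{t}\,dt,\qquad T>0\ \text{is nondecreasing},\qquad T(Ax)\ge2T(x)
\end{equation}
for some $A>1$ and all $x>0$. For $x<0$ we put $Q=+\infty$ and $w=0$.

\smallskip
\emph{Throughout the paper, the positive constants $C$, $c$, $n_0$ and the constants implied by $O$ and $\asymp$ are absolute in class I and depend only on $A$ in class II.} The only exception is Corollary~\ref{cor}, where the weight is fixed.

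Let $n\ge1$ and $N=n+(1+p)/2$. The equilibrium measure $\mu_n$ is the measure of total mass $N$ that minimizes
\[
\iint\log\frac1{|x-t|}\,d\mu(x)\,d\mu(t)+\int Q\,d\mu .
\]
It is known \cite[Chapters I and IV]{ST} that $\mu_n$ is supported by an interval $[\alpha_n,\beta_n]$, with $\alpha_n=0$ in class II. Moreover, for some constant $l_n$,
\begin{equation}\label{EL}
V(x):=Q(x)+l_n-2\int\log|x-t|\,d\mu_n(t)\ge0,\qquad V=0\ \text{ on }[\alpha_n,\beta_n].
\end{equation}
For $x\in(\alpha_n,\beta_n)$ set
\[
M_n(x)=\min\{\mu_n([\alpha_n,x]),\ \mu_n([x,\beta_n])\}.
\]

\begin{theorem}\label{T1}
For every weight of class I or II, every $n\ge1$ and every $x\in(\alpha_n,\beta_n)$,
\begin{multline}\label{main}
w(x)^{1/2}\big((x-\alpha_n)(\beta_n-x)\big)^{1/4}P_n(x)\\
=\sqrt{\frac2\pi}\Big(\cos\Big(\pi\mu_n([x,\beta_n])-\frac\pi4\Big)+r_n(x)\Big),
\end{multline}
where
\[
|r_n(x)|\le\frac{C}{\log(2+M_n(x))}.
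\]
\end{theorem}

For complex $z\notin[\alpha_n,\beta_n]$, the Ansatz is
\[
\A_n(z)=\frac{\exp\big(\int\log(z-t)\,d\mu_n(t)-l_n/2\big)}
{\sqrt{2\pi}\,(z-\alpha_n)^{1/4+p/2}(z-\beta_n)^{1/4}} .
\]
We take it positive for $z>\beta_n$. It is single-valued because of the choice of $N$. Let $\widetilde M_n(z)$ be the $\mu_n$-measure of the disc with center $z$ and radius $2\dist(z,[\alpha_n,\beta_n])$.

\begin{theorem}\label{T2}
For every weight of class I or II and every $n\ge1$,
\begin{equation}\label{cx}
\Big|\frac{P_n(z)}{\A_n(z)}-1\Big|\le C\big(1+\widetilde M_n(z)\big)^{-c},\qquad z\notin[\alpha_n,\beta_n].
\end{equation}
In particular, Nevai's bound
\begin{equation}\label{Nevai}
w(x)P_n(x)^2\le C\,\big|(x-\alpha_n)(\beta_n-x)\big|^{-1/2}
\end{equation}
holds on the whole real line.
\end{theorem}

Our third result is Freud's asymptotics with a universal rate.

\begin{theorem}\label{T3}
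For every weight of class I or II and every $n\ge n_0$,
\[
\Big|a_n-\frac{\beta_n-\alpha_n}4\Big|+\Big|b_n-\frac{\alpha_n+\beta_n}2\Big|\le Cn^{-c}(\beta_n-\alpha_n).
\]
\end{theorem}

The logarithm in Theorem~\ref{T1} is the true order of the remainder.

\begin{proposition}\label{sharp}
For $w=e^{-|x|}$ and all large even $n$, one has $\sup_{|x|\le1}|r_n(x)|\ge c/\log n$. Here $M_n(x)\asymp n$ for $|x|\le1$.
\end{proposition}

\subsection{Classification}

By Theorem~\ref{T3}, every weight of class II is critical: $\gamma_n=1+O(n^{-c})$. The choice $Q=x^{1/\sigma}$ gives $a_n\asymp n^\sigma$ with an arbitrary $\sigma>0$. The regular and singular cases of \cite{Y1} become different when the spectral parameter is kept fixed.

\begin{corollary}\label{cor}
$1^0$ Let $w$ be of class I, or of class II with $\sum a_n^{-1/2}=\infty$. Then the remainders in \eqref{main} and \eqref{cx} tend to zero at every interior point $x$ of the support of $w$ and at every non-real $z$. The operator $J_0$ is essentially self-adjoint.

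$2^0$ Let $w$ be of class II with $\sum a_n^{-1/2}<\infty$. Then, for every $x>0$, the sequences $\mu_n([0,x])$ and $a_n^{1/4}P_n(x)$ are bounded. The operator $J_0$ has deficiency indices $(1,1)$.
\end{corollary}

For powers, this gives the borderline $\sigma=2$ and the amplitude $n^{-\sigma/4}$ of \cite[Sect.~6]{Y1}. The self-adjointness assertions are included for comparison; in terms of $Q$ they go back to the tests of Carleman and Krein. Figure~1 collects the cases.

\begin{figure}[ht]
\centering
\begin{tabular}{l|l|l}
 & Regular & Singular\\ \hline
Class I & always & never\\ \hline
Class II ($\gamma_n\to1$) & $\sum a_n^{-1/2}=\infty$ & $\sum a_n^{-1/2}<\infty$\\ \hline
\end{tabular}
\caption{Behavior at a fixed point}
\end{figure}

\subsection{Comparison with the Liouville--Green formula}

For $w=e^{-x^2}$, the function $w^{1/2}P_n$ solves the equation $-u''+x^2u=(2n+1)u$, and $\pi\mu_n'(x)=\sqrt{2n+1-x^2}$. Then \eqref{main} is the usual Liouville--Green formula.

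In general, let $[\alpha(t),\beta(t)]$ be the support of the equilibrium measure of mass $t$. Denote by $\varpi_t$ the arcsine distribution of this interval and by $g_t$ its Green function with pole at infinity. The intervals increase with $t$, and by \cite{BR}
\begin{equation}\label{BR}
\mu_n=\int_0^N\varpi_t\,dt,\qquad Q(x)=\min Q+2\int_0^\infty g_t(x)\,dt,\quad x\in\operatorname{supp}w .
\end{equation}
In view of Theorem~\ref{T3}, the phase in \eqref{main} is therefore a smoothed form of the sum $\sum\arccos\frac{x-b_m}{2a_m}$, and the amplitude corresponds to $(4a_n^2-(x-b_n)^2)^{-1/4}$. So \eqref{main} is also the Liouville--Green formula for the difference equation \eqref{RR}.

\subsection{Scheme of the proof}

A. Convexity makes the density of $\mu_n$ a positive superposition of translates of one kernel. This gives it a fixed amount of regularity in the mean square.

B. After division by $\A_n$, polynomials become elements of a Hardy space. Their reproducing kernel differs from the Szeg\H{o} kernel by a remainder which is controlled by a Hankel operator with an oscillating symbol. On a scale containing $M$ zeros, the relative size of this remainder is $O(M^{-c})$.

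C. The Christoffel--Darboux formula expresses the value of $P_n$ on one dyadic scale through its value on the preceding scale. This leads to a Volterra inequality in which the scale is the independent variable. Its coefficients are summable by step B.

D. On the smallest scales the regularity of the density improves by a logarithm. This allows us to reach the real axis.

Several ingredients are classical. Discretization of the equilibrium measure and comparison with Bernstein--Szeg\H{o} weights are used in \cite{To,Ra,LL01}. For the use of scattering data and Hardy spaces in this subject, see \cite{GC,PY}. Pointwise information is extracted from Szeg\H{o}-type quantities inside the disc, by a different method, in \cite{BD}. The order ``Ansatz, remainder, Volterra equation'' is taken from \cite{Y1}. Step C is what frees us from any local analysis at the endpoints.

Step A occupies Sect.~3 and step B occupies Sect.~4. Steps C and D are carried out in Sect.~5. Proposition~\ref{sharp} and Corollary~\ref{cor} are proved in Sect.~6.

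\section{Equilibrium measure}

This section contains all the consequences of convexity that we need.

\subsection{Preliminaries}

Fix $n$ and write $\mu=\mu_n$. Our theorems are invariant under increasing affine changes of variable and under multiplication of $w$ by constants. So we suppose that
\[
[\alpha_n,\beta_n]=[-2,2],\qquad l_n=0,\qquad w=(x+2)^pe^{-Q}.
\]
Put $T=Q'$ in class I and $T=(x+2)Q'$ in class II. In both cases $T$ is nondecreasing. \emph{Until Sect.~5.4 we assume that $T$ is finite and locally H\"older continuous}, on $\R$ or on $[-2,\infty)$, respectively. No constant will depend on this assumption.

We use the standard formula for the density; see \cite[Chapter~IV]{ST}, \cite[Chapter~2]{LL01} and \cite{LL05}. For $|x|<2$, the expression
\begin{equation}\label{dens}
\frac{\sqrt{4-x^2}}{2\pi^2}\int_{-2}^2\frac{T(x)-T(t)}{x-t}\,\frac{dt}{\sqrt{4-t^2}}
\end{equation}
equals $\mu'(x)$ in class I and $(x+2)\mu'(x)$ in class II. Set
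\[
\nu(\theta)=2|\sin\theta|\,\mu'(2\cos\theta).
\]
This function is even and $2\pi$-periodic, and its integral over a period is $2n+1+p$. For an interval $I$, we write $\nu(I)=\int_I\nu\,d\theta$ and $\nu_I=\nu(I)/|I|$.

Let $y(\theta)=\log\tan(\theta/2)$ and $\Gamma(y)=\log\coth(|y|/2)$. If $T$ is the unit step at $2\cos\phi$ and $x=2\cos\theta$, then an elementary integration shows that \eqref{dens} equals $(2\pi^2)^{-1}\Gamma(y(\theta)-y(\phi))$. Hence
\begin{equation}\label{rep}
\nu(\theta)=\pi^{-2}Z(\theta)\int_\R\Gamma(y(\theta)-y_0)\,d\rho(y_0),\qquad0<\theta<\pi .
\end{equation}
Here $\rho$ is the image of the positive measure $dT$. The factor $Z$ equals $\sin\theta$ in class I and $\frac12\tan(\theta/2)$ in class II.

\subsection{Estimates of the density}

Put $s(\theta)=\dist(\theta,\pi\mathbb Z)$. We call an interval $I=[\theta_0-r,\theta_0+r]$ \emph{inner} if $r\le s(\theta_0)/2$. For such an interval, set
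\[
\kappa_I=\frac{\nu_I}{\log(s(\theta_0)/r)} .
\]

\begin{lemma}\label{loc}
For every inner interval $I$ and every $h>0$,
\begin{gather}
\nu(\theta)\ge c\,\nu_I,\qquad\theta\in I,\label{low}\\
\iint_{\theta,\theta'\in I,\ |\theta-\theta'|\le h}|\nu(\theta)-\nu(\theta')|^2\,d\theta\,d\theta'\le C\kappa_I^2h^2.\label{bes}
\end{gather}
\end{lemma}

\begin{proof}
We may suppose that $I\subset(0,\pi)$. By linearity and Minkowski's inequality, it is enough to take for $\rho$ the unit mass at a point $y_0$. Write $s=s(\theta_0)$. On $I$ we have $y'\asymp1/s$, $Z\asymp Z(\theta_0)$ and $|Z'|\le CZ/s$. Let
\[
X=y(I),\qquad \ell=|X|\asymp r/s,\qquad d=\dist(y_0,X),\qquad\Gamma_*=\Gamma(d+\ell).
\]
The function $\Gamma$ decreases in $|y|$, and $\Gamma(y)\asymp e^{-|y|}\log(2+1/|y|)$. Therefore $\Gamma(y-y_0)\ge\Gamma_*$ on $X$, and the mean square of this function over $X$ is at most $C\Gamma_*^2$. This gives $\nu_I\asymp Z(\theta_0)\Gamma_*$ and \eqref{low}.

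We have $\int_\R|\Gamma(y+t)-\Gamma(y)|^2dy\le C|t|$ and $|\Gamma'(y)|=1/\sinh|y|$. Consequently
\[
\iint_{y,y'\in X,\ |y-y'|\le h}|\Gamma(y-y_0)-\Gamma(y'-y_0)|^2\,dy\,dy'\le Ch^2\min\Big\{1,\frac{\ell}{\sinh d}\Big\}^2 .
\]
The minimum is at most $C\Gamma_*/\log(2+1/\ell)$. This is clear for $d\le\ell$ and for $d\ge1$. For $\ell<d<1$ it holds because $t\log(2+1/t)$ increases. The estimate keeps its form when we return to the variable $\theta$. The variation of $Z$ adds at most $Ch^2\nu_I^2(r/s)^2$. This proves \eqref{bes}.
\end{proof}

\begin{lemma}\label{dbl}
For all intervals $I'\subset I$,
\begin{equation}\label{D}
c\,(|I'|/|I|)^{C}\le\nu(I')/\nu(I)\le C\,(|I'|/|I|)^{c}.
\end{equation}
\end{lemma}

\begin{proof}
Both inequalities are standard consequences of the doubling property $\nu(2I)\le C\nu(I)$, which we now verify. Put $U(y)=\int e^{-|y-y_0|}d\rho(y_0)$. Then
\[
U(y')\le e^{|y-y'|}U(y),\qquad\Gamma*\rho\ge U,\qquad\int_y^{y+1}\Gamma*\rho\le CU(y).
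\]
Let $0<s\le\pi/2$. On $(0,s)$ we have $Z\,d\theta\asymp e^{2y}dy$, whence
\begin{equation}\label{edge}
\nu([0,s])\le Cs^2U(y(s))\le C\nu([s/2,s]).
\end{equation}
In class I, the same argument applies at the point $\pi$.

In class II, we have $Z\,d\theta\asymp dy$ on $(\pi-s,\pi)$. With $y=y(\pi-s)\ge0$, this gives
\[
\nu([\pi-s,\pi])\le C\int_y^\infty U\le CU(y)+C\rho([y,\infty)).
\]
Now $\rho([y,\infty))$ is the value of $T$ at the point where $x+2=4/(1+e^{2y})$. So \eqref{II} yields $\rho([y,\infty))\le2\rho([y,y+C])\le CU(y)$. Since $U(y)\le C\nu([\pi-s,\pi-s/2])$, the analog of \eqref{edge} holds at $\pi$ in class II too.

If $2I$ is inner, doubling follows from \eqref{low}. Otherwise $2I$ lies within distance $C|I|$ of a point of $\pi\mathbb Z$. By periodicity we may suppose that $|I|\le2\pi$. Then $I$ contains an inner interval whose length and distance from this point are both comparable with $|I|$. Apply \eqref{edge}, the evenness of $\nu$, and \eqref{low} along a chain of boundedly many overlapping inner intervals. This gives $\nu(2I)\le C\nu(I)$.
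\end{proof}

Define the local spacing $\delta(\theta)$ by $\nu([\theta-\delta(\theta),\theta+\delta(\theta)])=1$. It is a $1$-Lipschitz function. For $\omega=(1-\eta)e^{i\theta}$, $0<\eta\le1$, put
\[
M(\omega)=\nu([\theta-\eta,\theta+\eta]),\qquad M^*(\theta)=\nu([\theta-s(\theta),\theta+s(\theta)]).
\]
The influence of the endpoints will be measured by the functions
\[
v_\pm(\zeta)=\Big(\frac{\delta_\pm}{\delta_\pm+1\mp\zeta}\Big)^{1/2},\qquad v=|v_+|+|v_-|,
\]
where $\delta_+=\delta(0)$ and $\delta_-=\delta(\pi)$. The intervals that define $M$ and $M^*$ lie within distance $C|1-\omega|$ of $2\pi\mathbb Z$ and within distance $C|1+\omega|$ of $\pi+2\pi\mathbb Z$. Hence \eqref{D} implies
\begin{equation}\label{v}
v(\omega)\le C\big(1+M(\omega)+M^*(\theta)\big)^{-c}.
\end{equation}

\subsection{The forbidden region}

For $0<|t|<1$, set
\[
m(t)=(\pi|t|)^{-1}e^{-V(t+1/t)}.
\]
In class II this function vanishes for $t<0$.

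\begin{lemma}\label{ext}
If $n\ge n_0$, then $m(t)\le Cv(t)$.
\end{lemma}

\begin{proof}
By the symmetry of class I, it suffices to consider $t>0$. Let $x=t+1/t$ and $d=x-2=(1-t)^2/t$. From \eqref{EL} we get $Q'(2)\ge2\int(2-u)^{-1}d\mu(u)>0$. Therefore $(x+2)Q'(x)\ge4Q'(2)$ in both classes, and
\[
V'(x)\ge2\int\frac{(x-2)(2+u)\,d\mu(u)}{(x+2)(2-u)(x-u)}\ge\frac cd\,\mu\big([2-\min\{d,1\},2]\big).
\]

Let $t\ge1/2$. Integrating and using \eqref{D}, we find that $V(x)\ge c\,\nu([0,1-t])$. If $1-t\ge\delta_+$, this is at least $c((1-t)/\delta_+)^c$. Thus $m(t)\le Cv_+(t)$.

Let $t<1/2$. For $d\ge1/2$ and $n\ge n_0$ we have $V'\ge cn/d\ge1/d$. Hence $V(x)\ge V(5/2)+\log(2d)$ and $m(t)\le m(1/2)\le Cv_+(t)$.
\end{proof}

\section{Reproducing kernels}

In this section we compare the Christoffel--Darboux kernel with the Szeg\H{o} kernel $k_\omega(\zeta)=(1-\bar\omega\zeta)^{-1}$ on every scale.

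We write $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ for the norm and the scalar product of $L^2(\mathbb T,d\theta/2\pi)$. The symbol $\Pi(\ldots)$ denotes the projection onto the span of those $\zeta^j$ for which $j$ satisfies the indicated condition. In particular, $\Pi_+=\Pi(j\ge0)$ and $\Pi_-=\Pi(j<0)$.

\subsection{Division by the Ansatz}

Let $z=\zeta+1/\zeta$, $|\zeta|<1$. Then $\A_n(z)=(2\pi)^{-1/2}\zeta^{-n}D(\zeta)$, where
\[
D(\zeta)=(1-\zeta)^{-1/2}(1+\zeta)^{-1/2-p}\exp\int_{-\pi}^\pi\log(1-\zeta e^{-it})\,\nu(t)\,dt .
\]
The function $D$ is outer and has real Taylor coefficients. For $\zeta=e^{i\theta}$, $0<\theta<\pi$, and $x=2\cos\theta$, relation \eqref{EL} gives
\begin{equation}\label{bv}
\zeta^{-n}D(\zeta)=w(x)^{-1/2}(4-x^2)^{-1/4}e^{-i\psi(\theta)/2},\qquad\psi(\theta)=2\pi\mu([x,2])-\frac\pi2 .
\end{equation}
Extend $\psi$ as an odd function, so that $\psi'=2\pi\nu$ off $\pi\mathbb Z$. On $\mathbb T$, set
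\[
\Theta=\zeta^{2n}\bar D/D=e^{i\psi},\qquad(SF)(\zeta)=\Theta(\zeta)F(\bar\zeta).
\]
The operator $S$ is unitary, and $S^2=I$.

Let $\Hh$ be the space of the functions $F(\zeta)=P(z)/\A_n(z)$ with $\deg P\le n$. For a polynomial $q$ of degree at most $2n$, we have $S(q/D)=\zeta^{2n}q(1/\zeta)/D$. Therefore
\[
\Hh=\{F=q/D:\ \deg q\le2n,\ SF=F\}\subset H^\infty .
\]
Changing variables separately on $[-2,2]$ and on its complement, we find that
\begin{equation}\label{norm}
2\int|P|^2w\,dx=\|F\|^2+\|F\|_m^2=:\|F\|_*^2,\qquad\|F\|_m^2=\int_{-1}^1|F|^2m\,dt .
\end{equation}
Put
\[
F_j=P_j/\A_n,\qquad K_\omega(\zeta)=\sum_{j=0}^n\overline{F_j(\omega)}F_j(\zeta).
\]
By \eqref{norm}, for every $F\in\Hh$,
\begin{equation}\label{repr}
\langle F,K_\omega\rangle_*=2F(\omega)=\langle F,k_\omega+Sk_\omega\rangle .
\end{equation}
In particular, $\|K_\omega\|\le2\|k_\omega\|$. Recall that $\|k_\omega\|\asymp(1-|\omega|)^{-1/2}$.

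\subsection{A polynomial model}

Let $I_+$ and $I_-$ be the arcs centered at $0$ and $\pi$ with $\nu(I_+)=1/2$ and $\nu(I_-)=1/2+p$. Their radii $h_\pm$ do not exceed $\delta_\pm$. Define
\[
\chi(\zeta)=\Big(\frac{1-\zeta}{h_++1-\zeta}\Big)^{1/2}\Big(\frac{1+\zeta}{h_-+1+\zeta}\Big)^{1/2+p}.
\]
Then $|\chi|\le1$ and $|\chi-1|^2\le Cv$.

The rest of the circle is the union of $2n$ symmetrically placed arcs $I_j$ with $\nu(I_j)=1$. Let $\ell_j=|I_j|$, let $t_j$ be the $\nu$-barycenter of $I_j$, and put
\[
\lambda_j=e^{-\ell_j+it_j},\qquad R(\zeta)=\prod_{j=1}^{2n}(1-\bar\lambda_j\zeta),\qquad W=\frac{R}{\chi D}.
\]
The functions $R$ and $W$ are outer and have real Taylor coefficients.

\begin{lemma}\label{model}
$|W|\asymp1$ in the unit disc.
\end{lemma}

\begin{proof}
Since $W$ is outer, it is enough to consider $\zeta=e^{i\theta}$. The upper bound in \eqref{D} shows that, for every arc $I$,
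\begin{equation}\label{logs}
\frac1{\nu(I)}\int_I\log|\zeta-e^{it}|\,\nu(t)\,dt=\log\big(|I|+\dist(\theta,I)\big)+O(1).
\end{equation}
So the arcs $I_\pm$ contribute $\nu(I_\pm)\log|h_\pm+1\mp\zeta|+O(1)$ to $\log|D|$. These terms are canceled by the denominators of $\chi$.

Let $d_j=\ell_j+\dist(\theta,I_j)$. We claim that
\[
\log|1-\bar\lambda_j\zeta|-\int_{I_j}\log|\zeta-e^{it}|\,\nu(t)\,dt=-\ell_j/2+O(\ell_j^2/d_j^2).
\]
For $d_j\le2\ell_j$ this follows from \eqref{logs}. Otherwise we use Taylor's formula at the barycenter and the identity
\[
|1-\bar\lambda_j\zeta|^2=e^{-\ell_j}\big(4\sinh^2(\ell_j/2)+|\zeta-e^{it_j}|^2\big).
\]

Clearly $\sum\ell_j\le2\pi$. The interval with center $\theta$ and radius $d_j$ contains $I_j$, so $d_j\ge\delta(\theta)$. Applying both parts of \eqref{D}, we get $\ell_j/d_j\le C(\delta(\theta)/d_j)^c$. Therefore
\[
\sum_j\frac{\ell_j^2}{d_j^2}\le C\int_\R\frac{\delta(\theta)^c\,dt}{(\delta(\theta)+|t|)^{1+c}}\le C .\qedhere
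\]
\end{proof}

Let $B$ be the Blaschke product with zeros $0,\lambda_1,\ldots,\lambda_{2n}$, so that $B=\zeta^{2n+1}\bar R/R$ on $\mathbb T$. Then
\begin{equation}\label{KB}
H^2\ominus BH^2=\{q/R:\ \deg q\le2n\}.
\end{equation}

\begin{lemma}\label{Nik}
If $F\in\Hh$, $|\zeta|\le1$ and $\arg\zeta=\theta$, then $|F(\zeta)|\le C\delta(\theta)^{-1/2}\|F\|$.
\end{lemma}

\begin{proof}
Write $F=\chi Wf$ with $f=q/R$. The reproducing kernel of the space \eqref{KB} satisfies
\[
\frac{1-|B(\zeta)|^2}{1-|\zeta|^2}\le1+\sum_j\frac{1-|\lambda_j|^2}{|1-\bar\lambda_j\zeta|^2}\le1+C\sum_j\frac{\ell_j}{d_j^2}\le\frac C{\delta(\theta)}.
\]
Thus $|f(\zeta)|^2\le C\|f\|^2/\delta(\theta)$. In particular, for small $c$, the arcs of radii $c\delta_\pm$ around $0$ and $\pi$ carry at most half of $\|f\|^2$. Outside these arcs $|\chi|\asymp1$. Hence $\|f\|\le C\|F\|$.
\end{proof}

\subsection{Estimate of the remainder}

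\begin{lemma}\label{ker}
If $n\ge n_0$ and $|\omega|<1$, then
\[
\|K_\omega-k_\omega-Sk_\omega\|\le C\mathcal E,\qquad\text{where}\quad\mathcal E=\|\Pi_-Sk_\omega\|+v(\omega)^{1/2}\|k_\omega\|.
\]
\end{lemma}

\begin{proof}
Write $k=k_\omega$ and $H=k+Sk$. We have $|\arg v_\pm|\le\pi/4$, and $|k|^2/\|k\|^2$ is the Poisson kernel. Therefore
\begin{equation}\label{Poi}
\|v^{1/2}Sk\|^2=\|v^{1/2}k\|^2\le\sqrt2\,v(\omega)\|k\|^2.
\end{equation}

We first approximate $H$ by an element of $\Hh$. By \eqref{KB},
\[
k/W=q/R+Bh,\qquad\deg q\le2n,\qquad h=\Pi_+(\bar Bk/W).
\]
On $\mathbb T$ we have $\bar\zeta B/\bar W=W^{-1}(\bar\chi/\chi)\Theta$. The substitution $\zeta\mapsto\bar\zeta$ therefore gives
\[
\|h\|=\big\|\Pi_-\big(W^{-1}(\bar\chi/\chi)Sk\big)\big\|\le C\big\|\Pi_-\big((\bar\chi/\chi)Sk\big)\big\|\le C\mathcal E .
\]
Here we used $W^{-1}\in H^\infty$, the bound $|\bar\chi/\chi-1|\le4|\chi-1|$ and \eqref{Poi}. Since $q/D=\chi k-\chi WBh$, it follows that $\|q/D-k\|\le C\mathcal E$. So the function $f=q/D+S(q/D)\in\Hh$ satisfies $\|f-H\|\le C\mathcal E$.

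Next we estimate $\|f\|_m$. We use two classical facts \cite{Du,Ga}. The Fej\'er--Riesz inequality states that $\int_{-1}^1|g|^2dt\le\pi\|g\|^2$ for $g\in H^2$. By the Helson--Szeg\H{o} theorem, $\Pi_+$ is bounded in $L^2(|v_\pm|\,d\theta)$ with an absolute constant, because $|\arg v_\pm|\le\pi/4$. Apply the first fact to $f-\Pi_+H$ and to $v_\pm^{1/2}\Pi_+H$. Together with Lemma~\ref{ext} and \eqref{Poi}, this gives
\[
\|f\|_m\le C\|f-\Pi_+H\|+C\|v^{1/2}\Pi_+H\|\le C\|f-H\|+C\|v^{1/2}H\|\le C\mathcal E .
\]

Finally, take $F=K_\omega-f$ in \eqref{repr}. We get $\|F\|_*^2=\langle F,H-f\rangle-\langle F,f\rangle_m$. Hence $\|F\|_*\le C\mathcal E$.
\end{proof}

\subsection{Oscillation}

We now show that $\Theta$ oscillates with the local frequency $2\pi\nu$. Let $\mathsf D=-i\,d/d\theta$ on $\mathbb T$.

\begin{lemma}\label{osc}
Let $g$ be a Lipschitz function on $\mathbb T$ supported in an inner interval $I$. Then, for $\phi\in C_0^\infty(\R)$ and $\Lambda>0$,
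\begin{equation}\label{psd}
\big\|\phi(\mathsf D/\Lambda)(g\Theta)-\phi(2\pi\nu/\Lambda)\,g\Theta\big\|\le C_\phi\big(\Lambda^{-1}\|g'\|+\kappa_I\Lambda^{-3/2}\|g\|_\infty\big).
\end{equation}
Moreover,
\begin{equation}\label{lowfr}
\|\Pi(j\le c\nu_I)(g\Theta)\|\le C\big(\nu_I^{-1}\|g'\|+\kappa_I\nu_I^{-3/2}\|g\|_\infty\big).
\end{equation}
\end{lemma}

\begin{proof}
Put $u=g\Theta$ and $\Delta_h(\theta)=u(\theta+h)-e^{ih\psi'(\theta)}u(\theta)$. Let $|h|<\pi$. If both $\theta$ and $\theta+h$ lie in $I$, then
\[
|\Delta_h(\theta)|\le|g(\theta+h)-g(\theta)|+2\pi\|g\|_\infty\Big|\int_\theta^{\theta+h}(\nu(\theta')-\nu(\theta))\,d\theta'\Big|.
\]
Otherwise $|\Delta_h(\theta)|=|g(\theta+h)-g(\theta)|$. By the Schwarz inequality and \eqref{bes},
\[
\|\Delta_h\|\le C\big(|h|\,\|g'\|+\kappa_I|h|^{3/2}\|g\|_\infty\big).
\]
This is also true for $|h|\ge\pi$, since $\|g\|\le C\|g'\|$. Write $\phi(\xi)=\int\hat\phi(h)e^{ih\xi}dh$. The function on the left of \eqref{psd} equals $\int\hat\phi(h)\Delta_{h/\Lambda}\,dh$, and \eqref{psd} follows.

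By \eqref{low}, we have $2\pi\nu\ge2\Lambda_0$ on $I$ with $\Lambda_0=c\nu_I$. Use \eqref{psd} with $\Lambda=\Lambda_0$ and a function $\phi$ which equals $1$ on $[-1,1]$ and is supported in $(-2,2)$. Then use it with $\Lambda=2^k\Lambda_0$, $k\ge0$, and a function which equals $1$ on $[-2,-1]$ and is supported in $(-\infty,0)$. In all these cases $\phi(2\pi\nu/\Lambda)g=0$. Summation gives \eqref{lowfr}.
\end{proof}

\begin{theorem}\label{kernel}
Let $n\ge n_0$, $\eta=1-|\omega|>0$ and $1-|\zeta|\ge\eta/2$. Then
\[
|K_\omega(\zeta)-k_\omega(\zeta)|\le C\eta^{-1}M(\omega)^{-c}.
\]
\end{theorem}

\begin{proof}
Since $\|K_\omega\|\le2\|k_\omega\|$, we may suppose that $M=M(\omega)$ is large. Let $Y\ge10$. Take the partition of unity on $\mathbb T$ by tent functions on a uniform grid with step $\asymp\eta/Y$. It splits $k_\omega(e^{-i\theta})$ into pieces $g$ supported on intervals $I$.

Discard the pieces for which $I$ is not inner, and those for which $I$ is farther than $Y\eta$ from $-\arg\omega$. The sum of the discarded pieces has norm at most $C(Y\eta)^{-1/2}$. At most $CY^2$ pieces remain. For each of them, by \eqref{D} and the evenness of $\nu$,
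\[
\nu_I\ge cY^{-C}M/\eta,\qquad\kappa_I\le C\nu_I,\qquad\|g'\|\le CY\eta^{-3/2},\qquad\|g\|_\infty\le\eta^{-1}.
\]
Apply \eqref{lowfr} and take for $Y$ a sufficiently small power of $M$. We obtain
\[
\|\Pi(j\le M^{1/2}/\eta)Sk_\omega\|\le C\eta^{-1/2}\big(Y^{-1/2}+Y^CM^{-1/2}\big)\le C\eta^{-1/2}M^{-c}.
\]
Also $\|\Pi(j>M^{1/2}/\eta)k_\zeta\|\le e^{-M^{1/2}/2}\|k_\zeta\|$. Hence $|\langle Sk_\omega,k_\zeta\rangle|\le C\eta^{-1}M^{-c}$. It remains to write $K_\omega(\zeta)=\langle K_\omega,k_\zeta\rangle$ and to use Lemma~\ref{ker} and \eqref{v}.
\end{proof}

\section{Orthogonal polynomials}

We now pass from the kernel to individual polynomials, beginning with the largest scale.

\subsection{Recurrence coefficients}

For $|\omega|\le1/2$ we have $M(\omega)\asymp n$. So, for $n\ge n_0$, Theorem~\ref{kernel} gives
\[
\sum_{k=0}^nF_{n-k}(\zeta)F_{n-k}(\omega)=\sum_{k=0}^\infty\zeta^k\omega^k+O(n^{-c}),\qquad|\zeta|,|\omega|\le1/2 .
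\]
The Taylor series of $F_{n-k}$ begins with a positive multiple of $\zeta^k$. Comparing successively the coefficients of $1$, $\omega$ and $\omega^2$, we find that
\begin{equation}\label{macro}
F_{n-k}(\zeta)=\zeta^k+O(n^{-c}),\qquad k=0,1,2,\quad|\zeta|\le1/2 .
\end{equation}
The functions $F_j$ satisfy \eqref{RR} with $z=\zeta+1/\zeta$. Compare the two lowest Taylor coefficients in the equations with the indices $n-1$ and $n-2$. This shows that $a_{n-1}$ and $a_{n-2}$ equal $1+O(n^{-c})$, while $b_{n-1}$ and $b_{n-2}$ are $O(n^{-c})$.

The same result with $n+1$ in place of $n$ yields the affinely invariant relations
\[
a_n/a_{n-1}=1+O(n^{-c}),\qquad b_n-b_{n-1}=O(a_{n-1}n^{-c}).
\]
This proves Theorem~\ref{T3}.

\subsection{A Volterra inequality}

Put $G(\zeta)=\zeta F_n(\zeta)$ and
\[
[\zeta,\omega]=(\omega-\zeta)(1-\zeta\omega)K_{\bar\omega}(\zeta).
\]
By the Christoffel--Darboux formula,
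\[
[\zeta,\omega]=G_1(\zeta)G(\omega)-G(\zeta)G_1(\omega),\qquad G_1(\zeta)=a_n\zeta P_{n+1}(z)/\A_n(z).
\]
Eliminating $G_1$, we arrive at the identity
\begin{equation}\label{three}
G(\zeta)\,[\omega,\bar\omega]=G(\omega)\,[\zeta,\bar\omega]-\overline{G(\omega)}\,[\zeta,\omega].
\end{equation}

We shall use it when $\eta=1-|\omega|\le C\Im\omega$ and $|\zeta-\omega|\le4\eta$. Then
\begin{equation}\label{geom}
|a-\zeta|\,|1-\zeta a|\le C\eta\Im\omega\qquad\text{for }a=\omega\text{ and }a=\bar\omega .
\end{equation}
Denote by $\Ll_\omega$ the affine function with real coefficients that agrees with $G$ at $\omega$ and $\bar\omega$:
\[
\Ll_\omega(\zeta)=\frac{G(\omega)(\bar\omega-\zeta)-\overline{G(\omega)}(\omega-\zeta)}{\bar\omega-\omega}.
\]
Suppose in addition that $1-|\zeta|\ge\eta/2$. By Theorem~\ref{kernel} and \eqref{geom},
\begin{equation}\label{br}
[\zeta,a]=a-\zeta+O\big(M(\omega)^{-c}\Im\omega\big),\qquad a=\omega,\ \bar\omega .
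\end{equation}
This includes the case $\zeta=\omega$. So, if $M(\omega)$ is large enough, \eqref{three} gives
\begin{equation}\label{step}
|G(\zeta)-\Ll_\omega(\zeta)|\le CM(\omega)^{-c}|G(\omega)|.
\end{equation}

\begin{proposition}\label{disc}
For all $n\ge1$ and $|\zeta|<1$,
\[
|F_n(\zeta)-1|\le C(1+M(\zeta))^{-c}.
\]
\end{proposition}

\begin{proof}
For bounded $n$ we have $\delta(\theta)\ge c$, and the assertion follows from Lemma~\ref{Nik} since $\|F_n\|^2\le2$. So let $n$ be large. By \eqref{macro} and symmetry, we may suppose that $\zeta=(1-\eta)e^{i\theta}$ with $\eta\le1/2$ and $0\le\theta\le\pi$.

Let $\eta_j=2^{-j-1}$ for $j\ge0$. Let $\theta_j$ be the point of $[\eta_j,\pi-\eta_j]$ nearest to $\theta$, and put $\omega_j=(1-\eta_j)e^{i\theta_j}$. Then $\Im\omega_j\ge c\eta_j$ and $|\omega_j-e^{i\theta}|\le2\eta_j$. Choose $k$ so that $\eta_{k+1}<\eta\le\eta_k$.

Suppose first that $M(\zeta)\ge M_0$, where $M_0$ is a large constant. By \eqref{D}, we have $M(\omega_j)\ge c2^{c(k-j)}M(\zeta)$ for $j\le k$. Thus \eqref{step} applies at each of these points, and the numbers $\varepsilon_j=M(\omega_j)^{-c}$ satisfy
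\[
\sum_{j\le k}\varepsilon_j\le CM(\zeta)^{-c}.
\]
The real affine function $\Ll_{\omega_{j+1}}-\Ll_{\omega_j}$ has modulus at most $C\varepsilon_j|G(\omega_j)|$ at the point $\omega_{j+1}$. Hence it obeys the same bound, with another constant, within distance $C\Im\omega_{j+1}$ of this point. This neighborhood contains $\zeta$ and all later points of the chain. By \eqref{macro}, $\Ll_{\omega_0}(\zeta)=\zeta+O(n^{-c})$ in the whole disc. Summing over $j$, we obtain the Volterra inequality
\[
|G(\omega_i)-\omega_i|\le Cn^{-c}+C\sum_{j<i}\varepsilon_j|G(\omega_j)|,\qquad i\le k .
\]
Iteration gives $|G(\omega_i)|\le C\exp(C\sum\varepsilon_j)\le C$. The same summation at the point $\zeta$ now yields
\[
|G(\zeta)-\zeta|\le Cn^{-c}+C\sum_{j\le k}\varepsilon_j\le CM(\zeta)^{-c}.
\]

Suppose next that $M(\zeta)<M_0$. Since $n$ is large, the same radius contains a point $\zeta'$ with $1/2\le|\zeta'|\le|\zeta|$ and $M(\zeta')=M_0$. Let $\omega$ be the last point of the chain for $\zeta'$. Then
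\[
|G(\omega)|\le C,\qquad|[\omega,\bar\omega]|\ge\Im\omega,\qquad1-|\omega|\asymp\delta(\theta).
\]
Lemma~\ref{Nik} gives $|K_\omega(\zeta)|+|K_{\bar\omega}(\zeta)|\le C/(1-|\omega|)$. By \eqref{three} and \eqref{geom}, $|G(\zeta)|\le C$.
\end{proof}

To deduce Theorem~\ref{T2}, let $\zeta=(1-\eta)e^{i\theta}$ and $\theta,t\in[0,\pi]$. Then
\[
|\zeta|\,|z-2\cos t|=|\zeta-e^{it}|\,|\zeta-e^{-it}|\asymp(\eta+|t-\theta|)(\eta+s(\theta)+|t-\theta|).
\]
So the inequality $|z-2\cos t|\le2\dist(z,[-2,2])$ forces $|t-\theta|\le C\eta$. Hence $\widetilde M_n(z)\le CM(\zeta)$, and \eqref{cx} follows. In particular, $|P_n|\le C|\A_n|$. Together with \eqref{EL}, this gives \eqref{Nevai}.

\subsection{Passage to the real axis}

Fix $x=2\cos\theta_0$, $0<\theta_0<\pi$, and write $M^*=M^*(\theta_0)$. Note that $M^*\ge M_n(x)$. In view of \eqref{bv} and \eqref{Nevai}, Theorem~\ref{T1} follows from the next assertion.

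\begin{proposition}\label{real}
If $M^*$ is large enough, then
\[
|F_n(e^{i\theta_0})-1-\Theta(e^{i\theta_0})|\le C\epsilon,\qquad\epsilon=1/\log M^*.
\]
\end{proposition}

\begin{proof}
\emph{Step 1: choice of scales.} Let $L=(M^*)^{c_1}$. By \eqref{v}, we can fix $c_1\in(0,1/6)$ so small that $v^{1/2}\le C/L$ on the radii with the arguments $\pm\theta_0$. Every negative power of $L$ is $O(\epsilon^2)$. Let $I=[\theta_0-r,\theta_0+r]$ be the interval with $\nu(I)=L^3$. Put
\[
\lambda=\nu_I,\qquad\eta=r/L^2,\qquad\omega=(1-\eta)e^{i\theta_0},
\]
so that $\lambda\eta=L/2$. By \eqref{D}, $s(\theta_0)/r\ge c(M^*)^c$. Thus $I$ is inner and $\kappa_I\le C\epsilon\lambda$. By \eqref{low}, $M(\omega)\ge cL$.

\emph{Step 2: a mean square estimate.} Let $a=\omega$ or $a=\bar\omega$. The function $k_a(e^{-i\theta})$ peaks at the center of $-I$ or of $I$. Multiply it by a cut-off supported in this interval, equal to $1$ on its middle half and with slope at most $2/r$. The product $g$ differs from $k_a(e^{-i\theta})$ by at most $Cr^{-1/2}=CL^{-1}\eta^{-1/2}$ in norm. Also $\|g'\|\le C\eta^{-3/2}$ and $\|g\|_\infty\le\eta^{-1}$. By \eqref{lowfr} and Lemma~\ref{ker},
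\begin{equation}\label{fine}
\|K_a-k_a-Sk_a\|\le CL^{-1}\eta^{-1/2}+C\epsilon\lambda^{-1/2}\eta^{-1}\le C\epsilon\lambda^{-1/2}\eta^{-1}.
\end{equation}
For $\zeta\in\mathbb T$, a direct calculation gives
\[
(a-\zeta)(1-\zeta a)(k_{\bar a}+Sk_{\bar a})(\zeta)=(a-\zeta)+\zeta^2\Theta(\zeta)(a-\bar\zeta).
\]
Substitute this into \eqref{three} for $\zeta$ on the arc $I_0=\{|\theta-\theta_0|\le\eta\}$. Using \eqref{geom} and \eqref{fine}, we see that
\[
G(\zeta)\frac{[\omega,\bar\omega]}{\bar\omega-\omega}-\Ll_\omega(\zeta)-\zeta^2\Theta(\zeta)\Ll_\omega(\bar\zeta)
\]
has norm $O(\epsilon\lambda^{-1/2})$ in $L^2(I_0)$. By \eqref{br}, the fraction equals $1+O(L^{-c})$. By Proposition~\ref{disc}, $G$ is bounded and $\Ll_\omega(\zeta)=\zeta+O(L^{-c})$ on $I_0$. Consequently, on $I_0$,
\begin{equation}\label{ms}
F_n-1-\Theta=e_1+e_2,\qquad|e_1|\le C\epsilon^2,\qquad\|e_2\|_{L^2(I_0)}\le C\epsilon\lambda^{-1/2}.
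\end{equation}

\emph{Step 3: large values of the density.} Bisect $I$ repeatedly until the pieces have length $\asymp1/\lambda$. This takes $O(\log L)=O(1/\epsilon)$ generations. By \eqref{bes}, the means of $\nu$ over a piece and over its parent differ by at most $C\kappa_I\le C\epsilon\lambda$. So the means over the final pieces are at most $C\lambda$. Again by \eqref{bes}, the squared $L^2(I)$-distance from $\nu$ to the step function formed by these means is at most $C\epsilon^2\lambda$. Therefore, with a suitable $\Lambda_1=C\lambda$,
\begin{equation}\label{peaks}
|\{\theta\in I:\ 2\pi\nu(\theta)\ge\Lambda/2\}|\le C\epsilon^2\lambda\Lambda^{-2},\qquad\Lambda\ge\Lambda_1 .
\end{equation}

\emph{Step 4: the pointwise estimate.} Now let $g$ be the tent function with $g(\theta_0)=1$ and half-width $\epsilon^{-2}\lambda^{-1}\le\eta$. Put $e=g(F_n-1-\Theta)$. We have $\|g'\|\le C\epsilon\lambda^{1/2}$, and \eqref{ms} gives $\|e\|\le C\epsilon\lambda^{-1/2}$. We claim that
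\begin{equation}\label{tail}
\|\Pi(|j|>\Lambda)u\|\le C\epsilon\lambda^{1/2}\Lambda^{-1},\qquad\Lambda\ge\Lambda_1,
\end{equation}
for each of the functions $u=g$, $g\Theta$ and $gF_n$.

For $g$ this follows from the bound on $g'$. For $g\Theta$, use \eqref{psd} with a function $\phi$ which equals $1$ for $1\le|\xi|\le2$ and vanishes for $|\xi|\le1/2$. Estimate the term $\phi(2\pi\nu/\Lambda)g\Theta$ by \eqref{peaks} and sum over dyadic multiples of $\Lambda$. Finally, $F_n\in H^\infty$ and $F_n=SF_n=\Theta\bar F_n$ on $\mathbb T$. Therefore
\begin{align*}
\|\Pi(j<-\Lambda)(gF_n)\|&\le\|F_n\|_\infty\|\Pi(j<-\Lambda)g\|,\\
\|\Pi(j>\Lambda)(gF_n)\|&\le\|F_n\|_\infty\|\Pi(j>\Lambda)(g\Theta)\|,
\end{align*}
and $\|F_n\|_\infty\le C$ by Proposition~\ref{disc}. This proves \eqref{tail}.

The function $e$ is continuous. The Schwarz inequality on dyadic blocks of its Fourier series now gives
\[
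|e(\theta_0)|\le C\Lambda_1^{1/2}\|e\|+C\epsilon\lambda^{1/2}\sum_{k\ge0}(2^k\Lambda_1)^{-1/2}\le C\epsilon .\qedhere
\]
\end{proof}

\subsection{Removal of the smoothness assumption}

Return to the original variable. In class I, put $Q_k(x)=\inf_t\big(Q(t)+k(x-t)^2\big)$. These functions are finite and convex, have Lipschitz derivatives, and grow at least linearly. In class II, define $Q_k$ by \eqref{II} with
\[
T_k(x)=\int_0^1T(xe^{-t/k})\phi(t)\,dt,\qquad0\le\phi\in C_0^\infty(0,1),\quad\int\phi\,dt=1 .
\]
This preserves $A$. Since $T(x)=O(x^c)$ at zero, $T_k$ is locally H\"older continuous on $[0,\infty)$.

In both cases $Q_k$ increases to $Q$. Hence the moments converge, and so do the polynomials $P_n$ and the recurrence coefficients. The equilibrium measures converge weakly to $\mu_n$. Indeed, their energies are bounded by the minimal energy for $Q$, so the family is tight, and by lower semicontinuity every limit point minimizes the energy for $Q$.

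By Lemma~\ref{dbl}, the mass of a subinterval of the support lies between two powers of its relative length, uniformly in $k$. It follows that the endpoints converge and that the distribution functions and the logarithmic potentials converge locally uniformly. By \eqref{EL}, the constants $l_n$ converge too. Since our constants do not depend on $k$, Theorems~\ref{T1}--\ref{T3} pass to the limit.

\section{Sharpness and consequences}

\subsection{The weight $e^{-|x|}$}

Let us prove Proposition~\ref{sharp}. By \eqref{dens}, we have $-\alpha_n=\beta_n=\pi N$ and
\[
\mu_n'(x)=\pi^{-2}\log\frac{\beta_n+\sqrt{\beta_n^2-x^2}}{|x|}.
\]
Let $\Lambda\asymp\log n$ be the large solution of the equation $\pi\Lambda=\log(2e\beta_n\Lambda)$. For even $n$, put
\[
u_n(t)=(-1)^{n/2}(\pi\beta_n/2)^{1/2}P_n(t/\Lambda).
\]
For real $t$ with $|t|\le\Lambda$, formula \eqref{main} reads
\[
u_n(t)=e^{|t|/(2\Lambda)}\Big(\cos\Big(t-\frac{t\log|t|}{\pi\Lambda}\Big)+r_n(t/\Lambda)\Big)+O(n^{-2}).
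\]
So the entire functions $f_n(t)=\Lambda(u_n(t)-\cos t)$ satisfy $|f_n(t)|\le C(1+|t|)^2$ on $[-\Lambda,\Lambda]$.

For real $x,y$ with $|x|,|y|\le1$, we have
\[
\int\log\Big(1+\frac{y^2}{(x-t)^2}\Big)\,d\mu_n(t)\le C\Lambda|y|+C .
\]
Thus the bound $|P_n|\le C|\A_n|$ gives $|u_n(t)|\le Ce^{C|\Im t|}$ for complex $t$ with $|t|\le\Lambda$. Apply the maximum principle to $f_n(t)e^{\pm iCt}(t\pm i)^{-2}$ in the two half-discs. It shows that the $f_n$ are locally uniformly bounded in $\mathbb C$.

Suppose that $\Lambda\sup_{|x|\le1}|r_n(x)|\to0$ along a sequence of even $n$. Then a subsequence of the $f_n$ converges to an entire function which equals
\[
\tfrac12|t|\cos t+\pi^{-1}t\log|t|\,\sin t
\]
on the real line. This is impossible, since that expression is not differentiable at zero. \qed

\subsection{Regular and singular weights}

Let us prove Corollary~\ref{cor}. Let $\Delta$ be a compact interval in the interior of the support of $w$. The remainders in part $1^0$ tend to zero as soon as $\mu_n(\Delta)\to\infty$ for every such $\Delta$.

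A weight of class I decays exponentially, so $a_0\cdots a_{n-1}\le(C_wn)^n$. Carleman's inequality then gives $\sum a_n^{-1}=\infty$, and $J_0$ is essentially self-adjoint. By Theorem~\ref{T3},
\[
\int^\infty\frac{dt}{\beta(t)-\alpha(t)}=\infty .
\]
If a point stays at a positive distance from all the intervals $[\alpha(t),\beta(t)]$, the integral of $g_t$ at this point therefore diverges. By the second formula \eqref{BR}, these intervals contain $\Delta$ for large $t$. By the first one, $\mu_n(\Delta)\to\infty$.

In class II, the second formula \eqref{BR} shows that $\beta(t)\to\infty$. For large $t$, both $\varpi_t(\Delta)$ and $\varpi_t([0,x])$ are comparable with $\beta(t)^{-1/2}$. By Theorem~\ref{T3} and the first formula \eqref{BR}, the corresponding masses of $\mu_n$ tend to infinity if $\sum a_n^{-1/2}=\infty$, and are bounded otherwise.

In the first case, \eqref{cx} and \eqref{EL} at $x=0$ give $|P_n(i)|\ge|\A_n(i)|/2\ge c\beta_n^{-1/4}$ for large $n$. Hence $\{P_n(i)\}\notin\ell^2$. In the second case, \eqref{Nevai} gives $P_n(x)^2\le C_xa_n^{-1/2}$. So every $x>0$ is an eigenvalue of $J_0^*$, and this operator cannot be self-adjoint. \qed

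\subsection{Comments}

Let $\mathbf P_n$ be the orthonormal polynomials of the even weight $e^{-Q(x^2)}$, with $Q$ as in \eqref{II}. Then $\mathbf P_{2n}(x)=P_n(x^2)$ for $p=-1/2$, and $\mathbf P_{2n+1}(x)=xP_n(x^2)$ for $p=1/2$. This is the correspondence used in \cite[Sect.~6]{Y1}. Through it, Theorems~\ref{T1} and \ref{T2} also apply to such even weights. Among them are the weights $e^{-|x|^\beta}$ with $0<\beta<1$, for which the Carleman condition fails.

A bound such as \eqref{Nevai} can be destroyed by multiplying the weight by a continuous factor that is bounded above and below \cite{Am}. So our results do not follow by comparison with a smooth weight of the same size.

We note the limits of what has been proved. The exponents $c$ in Theorems~\ref{T2} and \ref{T3} have not been optimized. Where $M_n(x)$ stays bounded, we obtain a bound rather than an asymptotic formula. This happens next to the endpoints, and at fixed points in the singular case. Finally, our assumptions concern the weight, so the results complement the theorems of \cite{Y1,Y2} on prescribed coefficients and do not contain them.

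\begin{thebibliography}{99}

\bibitem{Am} M.~U.~Ambroladze, On the possible rate of growth of polynomials orthogonal with a continuous positive weight, \emph{Mat. Sb.} 182 (1991).

\bibitem{AG} A.~I.~Aptekarev and J.~S.~Geronimo, Measures for orthogonal polynomials with unbounded recurrence coefficients, \emph{J. Approx. Theory} 207 (2016), 339--347.

\bibitem{BD} R.~Bessonov and S.~Denisov, Zero sets, entropy, and pointwise asymptotics of orthogonal polynomials, \emph{J. Funct. Anal.} 280 (2021).

\bibitem{BR} V.~S.~Buyarov and E.~A.~Rakhmanov, Families of equilibrium measures in an external field on the real axis, \emph{Sb. Math.} 190 (1999), 791--802.

\bibitem{DKMVZ} P.~Deift, T.~Kriecherbauer, K.~T.-R.~McLaughlin, S.~Venakides and X.~Zhou, Strong asymptotics of orthogonal polynomials with respect to exponential weights, \emph{Comm. Pure Appl. Math.} 52 (1999), 1491--1552.

\bibitem{Du} P.~L.~Duren, \emph{Theory of $H^p$ spaces}, Academic Press, 1970.

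\bibitem{Ga} J.~B.~Garnett, \emph{Bounded analytic functions}, Academic Press, 1981.

\bibitem{GC} J.~S.~Geronimo and K.~M.~Case, Scattering theory and polynomials orthogonal on the real line, \emph{Trans. Amer. Math. Soc.} 258 (1980), 467--494.

\bibitem{JN} J.~Janas and S.~Naboko, Jacobi matrices with power-like weights -- grouping in blocks approach, \emph{J. Funct. Anal.} 166 (1999), 218--243.

\bibitem{Kr} I.~Krasikov, An upper bound on Jacobi polynomials, \emph{J. Approx. Theory} 149 (2007), 116--130.

\bibitem{KM} T.~Kriecherbauer and K.~T.-R.~McLaughlin, Strong asymptotics of polynomials orthogonal with respect to Freud weights, \emph{Int. Math. Res. Not.} 1999, no.~6, 299--333.

\bibitem{LL92} A.~L.~Levin and D.~S.~Lubinsky, Christoffel functions, orthogonal polynomials, and Nevai's conjecture for Freud weights, \emph{Constr. Approx.} 8 (1992), 463--535.

\bibitem{LL01} E.~Levin and D.~S.~Lubinsky, \emph{Orthogonal polynomials for exponential weights}, Springer, 2001.

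\bibitem{LL05} E.~Levin and D.~S.~Lubinsky, Orthogonal polynomials for exponential weights $x^{2\rho}e^{-2Q(x)}$ on $[0,d)$, \emph{J. Approx. Theory} 134 (2005), 199--256.

\bibitem{LMS} D.~S.~Lubinsky, H.~N.~Mhaskar and E.~B.~Saff, A proof of Freud's conjecture for exponential weights, \emph{Constr. Approx.} 4 (1988), 65--83.

\bibitem{MM} K.~T.-R.~McLaughlin and P.~D.~Miller, The $\bar\partial$ steepest descent method for orthogonal polynomials on the real line with varying weights, \emph{Int. Math. Res. Not.} 2008.

\bibitem{NS} S.~Naboko and S.~Simonov, Titchmarsh--Weyl formula for the spectral density of a class of Jacobi matrices in the critical case, arXiv:1911.10282.

\bibitem{PY} F.~Peherstorfer and P.~Yuditskii, Asymptotic behavior of polynomials orthonormal on a homogeneous set, \emph{J. Anal. Math.} 89 (2003), 113--154.

\bibitem{Ra} E.~A.~Rakhmanov, Strong asymptotics for orthogonal polynomials, in: Lecture Notes in Math. 1550, Springer, 1993, 71--97.

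\bibitem{ST} E.~B.~Saff and V.~Totik, \emph{Logarithmic potentials with external fields}, Springer, 1997.

\bibitem{To} V.~Totik, \emph{Weighted approximation with varying weight}, Lecture Notes in Math. 1569, Springer, 1994.

\bibitem{Y1} D.~R.~Yafaev, Asymptotic behavior of orthogonal polynomials. Singular critical case, \emph{J. Approx. Theory} 262 (2021).

\bibitem{Y2} D.~R.~Yafaev, Spectral theory of Jacobi operators with increasing coefficients. The critical case, \emph{J. Spectr. Theory} 13 (2023), 1393--1444.

\end{thebibliography}
\end{document}
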